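\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{ddef}[subsubsection]{Definition}

\newcommand{\mk}{\Bbbk}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\SG}{\mathrm{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\OB}{\mathcal{OB}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
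\newcommand{\sHom}{\mathsf{Hom}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\uExt}{\underline{\mathrm{Ext}}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Ver}{\mathsf{Ver}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\id}{\mathrm{id}}

\title[Local direct summands and fibre functors]{Local direct summands and fibre functors\\ via Brauer categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every symmetric tensor category over an algebraically closed field of characteristic $p>0$, with no restriction on its growth, has a fibre functor over a commutative algebra in the ultraproduct of the higher Verlinde categories. We also prove that an object $X$ of such a category is locally a direct summand of an object $Y$ if and only if every indecomposable representation of a symmetric group which occurs in the tensor powers of $X$ occurs in those of $Y$. This determines which tensor categories have a fibre functor over an algebra in a given Frobenius exact category, for instance in one of Deligne's interpolation categories. Both results rest on an exactness property of the oriented Brauer category.
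\end{abstract}

\maketitle

\section*{Introduction}

We study the local structure of symmetric tensor categories in positive characteristic, with no assumption on growth. A property holds \emph{locally} if it holds after extension of scalars to a non-zero commutative ind-algebra. Deligne's theorems in \cite{De1, De2} are proved by local methods. In characteristic zero short exact sequences split locally, objects of moderate growth are locally super vector spaces, and taking invariants then yields a fibre functor over an algebra. For objects of faster growth, the models are the generators of Deligne's categories \cite{De3} and of their abelian envelopes \cite{EHS}. The Ringel duality underlying those envelopes was extended to characteristic $p$ in \cite{Co1}, in tensor degrees below $p$. The general structure theory in characteristic $p$ has so far centred on moderate growth, and on the conjecture in \cite{BEO} that categories of moderate growth admit tensor functors to the union of the higher Verlinde categories $\Ver_{p^n}$. We refer to \cite{CEO} and \cite{CF} for the Frobenius exact and the finite case.

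Our first main result, Theorem~\ref{ThmSummand}, decides when one object is locally a direct summand of another, in any tensor category. Following \cite{Co4}, the braiding attaches to an object $X$ a set $\bB_X$ of indecomposable modules of symmetric groups. We prove that $X$ is locally a direct summand of $Y$ if and only if $\bB_X\subset\bB_Y$. We deduce a necessary and sufficient condition for a tensor category to have a fibre functor over an algebra in a given Frobenius exact category. For Deligne's categories in characteristic $p$, the condition is that the category be Frobenius exact and that only Young modules occur.

Our second main result, Theorem~\ref{ThmUniversal}, is an existence theorem for fibre functors with no hypothesis on the source. Let $\cV$ be the ultraproduct of the categories $\Ver_{p^n}$. Then \emph{every} tensor category has an exact symmetric monoidal functor to the modules over a non-zero commutative ind-algebra in $\cV$. The whole tower is needed here, since the statement fails for ultrapowers of any single $\Ver_{p^n}$.

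The common input is a version of the main step in \cite[\S 5]{Co1}, that large tensor superspaces are injective over the algebra of cap diagrams. We prove that the mixed tensor powers of any object of superexponential growth are free over the cups, in all degrees. As there are no bases to work with, we construct homotopies inside the oriented Brauer category by counting permutations. A homological argument with polynomial functors then passes from tensor powers to symmetric powers, and a form of Cramer's rule deals with the Frobenius twists of moderate growth.

We point out two limits of the results. The category $\cV$ has objects of infinite length, and we do not remove the algebra from the target of the fibre functor. In particular, our results neither use nor imply the conjecture in \cite{BEO}. Furthermore, $\bB_X$ determines $X$ up to local \emph{isomorphism} when $X$ has moderate growth, but in general numerical invariants such as those in \cite{EHO} intervene. We do not determine a complete set of these.

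Section~\ref{SecPrel} collects what we need on ind-algebras and polynomial functors. Section~\ref{SecBrauer} contains the result on the oriented Brauer category. Local direct summands are treated in Section~\ref{SecSummand} and fibre functors in Section~\ref{SecFibre}.

\subsection*{Notation}
We fix an algebraically closed field $\mk$ of characteristic $p>0$. A \emph{rigid abelian category} is an essentially small $\mk$-linear abelian rigid symmetric monoidal category in which $\End(\unit)$ is a field. It is a \emph{tensor category} if $\End(\unit)=\mk$ and all objects have finite length. Tensor functors are $\mk$-linear, exact and symmetric monoidal, and hence faithful. We identify a vector space $W$ with $W\otimes\unit$. The coinvariants and invariants of the symmetric group $\SG_n$ on $X^{\otimes n}$ are $\Sym^nX$ and $\Gamma^nX$.

\section{Tensor categories and polynomial functors}\label{SecPrel}

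\subsection{Local algebra}
Let $\cC$ be a rigid abelian category.

\subsubsection{}\label{Alg}
The unit of $\cC$ is simple, and tensoring with a non-zero object of $\Ind\cC$ is exact and faithful. An \emph{algebra} is a commutative algebra in $\Ind\cC$. Tensor products and filtered colimits of non-zero algebras are non-zero. Hence any set of local splittings can be realised over a single non-zero algebra $\Lambda$. We write $X_\Lambda=\Lambda\otimes X$.

The affine scheme $\sHom(X,Y)$ has as $\Lambda$-points the $\Lambda$-linear morphisms $X_\Lambda\to Y_\Lambda$. Addition makes its coordinate algebra
$$\cO(X,Y)=\Sym(X\otimes Y^\ast)$$
a connected graded Hopf algebra. The argument for the next lemma goes back to \cite{MM}.

\begin{lemma}\label{LemMM}
Let $R\subset B$ be connected graded Hopf algebras. For every morphism from $R$ to a non-zero algebra $\Lambda$, we have $\Lambda\otimes_RB\ne0$.
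\end{lemma}
\begin{proof}
Set $\bar B=B/R_+B$ and $F_n=R\cdot B_{\le n}$. Multiplication gives an epimorphism $R\otimes\bar B_n\to F_n/F_{n-1}$. Comultiplication followed by projection is an $R$-linear morphism $B\to B\otimes\bar B_n$ which kills $F_{n-1}$. The composite of the two is the inclusion $R\otimes\bar B_n\subset B\otimes\bar B_n$. Hence $B/R$ is filtered by the flat modules $R\otimes \bar B_n$ with $n>0$, and $\Lambda\to\Lambda\otimes_RB$ is a monomorphism.
\end{proof}

\subsubsection{}
We call $T\in\cC$ \emph{faithful} if $\mk\SG_m\to\End(T^{\otimes m})$ is injective for all $m$. In a tensor category the non-faithful objects are those of moderate growth, see \cite[\S 4]{CEO}. The proofs only use the following consequence of the argument of Regev and Latyshev, see \cite{Re}.

\begin{lemma}\label{LemRegev}
The non-faithful objects are closed under subquotients, duals, direct sums and tensor products.
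\end{lemma}
\begin{proof}
The first two cases are clear. Let $d_n(T)$ be the dimension of the image of $\mk\SG_n$ in $\End(T^{\otimes n})$. A relation in $\mk\SG_m$ rewrites any permutation with a decreasing subsequence of length $m$ in terms of lexicographically smaller ones. At most $(m-1)^{2n}$ permutations have no such subsequence. Hence $T$ is non-faithful if and only if $d_n(T)$ is exponentially bounded. Now use $d_n(T\otimes T')\le d_n(T)d_n(T')$ and $d_n(T\oplus T')\le4^n\max_a d_a(T)d_{n-a}(T')$.
\end{proof}

\subsection{Inductive systems}
For the rest of this section $\cC$ is a tensor category. We choose a faithful exact $\mk$-linear functor $\omega$ from $\cC$ to finite dimensional vector spaces. It need not be monoidal.

\subsubsection{}\label{DefB}
As in \cite{Co4}, we let $\bB_X$ be the set of isomorphism classes of indecomposable summands of the $\mk\SG_n$-modules $\omega(X^{\otimes n})$, for all $n$.

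For objects $M,N$ with an $\SG_n$-action, set $[M,N]=(M^\ast\otimes N)^{\SG_n}$. Let $W$ be a finite dimensional $\mk\SG_n$-module and $\lambda$ a linear form on $\End_{\SG_n}(W)$. Composition followed by $\lambda$ is a pairing $[M,W]\otimes[W,M]\to\unit$, or equivalently a morphism
$$\tau_\lambda(M):\;(W^\ast\otimes M)^{\SG_n}\to(W^\ast\otimes M)_{\SG_n}.$$
If we write $\lambda(f)=\mathrm{tr}(fc)$ with $c\in\End_{\mk}(W)$, then $\tau_\lambda$ is induced by $c^\ast\otimes\id_M$. It is therefore defined in any $\mk$-linear abelian category, is natural in $M$ and commutes with exact functors.

For indecomposable $W$, let $\tau_W$ correspond to the residue map $\End_{\SG_n}(W)\to\mk$. Then
\begin{equation}\label{eqTau}
W\in\bB_X\quad\Longleftrightarrow\quad\tau_W(X^{\otimes n})\ne0.
\end{equation}
In particular $\bB_X$ is independent of $\omega$ and invariant under tensor functors.

\begin{lemma}\label{LemDom}
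If every indecomposable summand of $\omega(M)$ is a summand of $\omega(N)$, then composition $[N,M]\otimes[M,N]\to[M,M]$ is an epimorphism.
\end{lemma}
\begin{proof}
Write $M\preceq N$ for the conclusion. This relation is transitive and $\omega(M)\preceq\omega(N)$. It thus suffices to prove $M\preceq W\preceq M$ for $W=\omega(M)$.

The morphism $[W,M]\otimes[M,W]\to[M,M]$ is the image of $[W,M]\boxtimes[M,W]\to(M\boxtimes M^\ast)^{\SG_n}$ under the exact functor $\cC\boxtimes\cC\to\cC$. Applying $\omega$ in the first factor and $\omega(-^\ast)^\ast$ in the second turns the latter morphism into the multiplication of $\End_{\SG_n}(W)$. Hence $M\preceq W$.

If a linear form $\lambda$ kills the image of $[M,W]\otimes[W,M]\to\End_{\SG_n}(W)$, then $\tau_\lambda(M)=0$. Applying $\omega$ gives $\tau_\lambda(W)=0$, so $\lambda=0$. Hence $W\preceq M$.
\end{proof}

\subsection{Polynomial functors}
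Fix $X,Y\in\cC$ and let $\cA$ be the set of objects $X^{\oplus a}\oplus Y^{\oplus b}$. We use the following variant of the strict polynomial functors in \cite{Co4}.

\subsubsection{}\label{Morita}
A \emph{polynomial functor} $F$ assigns an object $F(A)$ to each $A\in\cA$. To each $f:A_\Lambda\to A'_\Lambda$ it assigns $F(f):F(A)_\Lambda\to F(A')_\Lambda$, functorially in $f$ and naturally in $\Lambda$. This amounts to giving \emph{matrix coefficients} $F(A)\otimes F(A')^\ast\to\cO(A,A')$. Such a functor is the direct sum of its homogeneous parts, which we require to take values in $\cC$. A functor of degree $n$ is a module over the $\cC$-enriched category with morphism objects
$$\Gamma^n(A^\ast\otimes A')=[A^{\otimes n},A'^{\otimes n}].$$

Set $U=(X\oplus Y)^{\oplus n}$ and $\sE_n=\End_{\SG_n}(\omega(U^{\otimes n}))$. Each $A^{\otimes n}$ is a direct sum of summands of $U^{\otimes n}$. By Lemma~\ref{LemDom}, the enriched category is thus Morita equivalent to the ordinary finite dimensional algebra $\sE_n$. Hence functors of degree $n$ correspond to $\sE_n$-modules in $\cC$. Two-sided ideals of the enriched category correspond to ideals of $\sE_n$, compatibly with products. Likewise, functors in several covariant or contravariant variables correspond to modules in $\cC$ over tensor products of the $\sE_n$ and their opposites.

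The functors given by ordinary simple $\sE_n$-modules are called \emph{absolutely simple}. Every simple functor is the tensor product of one of these with a simple object of $\cC$. An absolutely simple functor $\varphi$ is \emph{cuspidal} if $\varphi(A\oplus A')=\varphi(A)\oplus\varphi(A')$, in which case $\varphi(f+g)=\varphi(f)+\varphi(g)$. For vector spaces, the cuspidal functors are the identity and the iterated Frobenius twists.

\subsubsection{}\label{Ext}
Let $\uHom(F,G)\in\Ind\cC$ represent $c\mapsto\Hom(c\otimes F,G)$. Call $P$ relatively projective if $\uHom(P,-)$ is exact, as is the case for the modules $\sE_n\otimes c$. Relatively projective resolutions define $\uExt^\bullet(F,G)$, and the K\"unneth formula holds for external products.

Precomposition with the diagonal $\cA\to\cA\times\cA$ and precomposition with the direct sum $\cA\times\cA\to\cA$ are exact, biadjoint and commute with the action of $\cC$. They therefore preserve relative projectives, and the adjunctions extend to $\uExt$. By a \emph{bifunctor} we mean a polynomial functor of $(A,A')$ which is covariant in $A$ and contravariant in $A'$.

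\begin{lemma}\label{LemCusp}
For every non-zero bifunctor $G$ there are cuspidal functors $\varphi_s$, indexed by a finite set $I\sqcup J$, such that
$$\uHom(\Pi,G)\ne0,\qquad\text{where}\quad\Pi(A,A')=\bigotimes_{i\in I}\varphi_i(A)\otimes\bigotimes_{j\in J}\varphi_j(A')^\ast.$$
\end{lemma}
\begin{proof}
Let $L$ be absolutely simple of positive degree and not cuspidal. Then $L(A_1\oplus A_2)$ has a simple subfunctor $c\otimes L_1(A_1)\otimes L_2(A_2)$ with $L_1,L_2$ of positive degree. By adjunction, $L$ is a quotient of $c\otimes L_1\otimes L_2$. By induction, every absolutely simple functor is a quotient of a tensor product of cuspidal functors and an object of $\cC$. The same holds for contravariant functors. Apply this to the two factors of a simple subfunctor of $G$.
\end{proof}

\section{The oriented Brauer category}\label{SecBrauer}

\subsection{The complex of cups}

\subsubsection{}
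Let $\OB(\delta)$ be the additive envelope of the oriented Brauer category, with generator $v$ of dimension $\delta\in\mk$. Any object $T$ of dimension $\delta$ in a rigid abelian category gives a symmetric monoidal functor with $v\mapsto T$. For finite sets $P,Q$ we put $v^{P,Q}=(v^\ast)^{\otimes P}\otimes v^{\otimes Q}$. Both $\Hom(v^{P,Q},\unit)$ and $\Hom(\unit,v^{P,Q})$ have the bijections $P\to Q$ as a basis.

Fix finite sets $I,J$. A \emph{matching} is a subset $\mu\subset I\times J$ on which both projections are injective. We write $I\backslash\mu$ and $J\backslash\mu$ for the sets of unmatched elements. The complex $K=K(I,J)$ has terms
$$K_n=\bigoplus_{|\mu|=n}v^{I\backslash\mu,\,J\backslash\mu}.$$
Its differential $d$ removes a pair $(i,j)$ from $\mu$ and inserts a cup at $i$ and $j$, with the Koszul signs for a fixed order on $I\times J$. We denote the image of $K$ under $v\mapsto T$ by $K(T)$.

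\begin{thm}\label{ThmKoszul}
Let $T$ be a faithful object of dimension $\delta\in\mk$ in a rigid abelian category. Then $H_n(K(T))=0$ for all $n>0$.
\end{thm}

The proof needs two lemmata. We may assume that $I$ and $J$ are non-empty.

\begin{lemma}\label{LemCount}
There are constants $C$ and $\theta<1$, depending only on $I$ and $J$, such that
$$\dim H^n\Hom(K\otimes v^{P,Q},\unit)\;\le\; C\,N!\,\theta^N,\qquad\text{with}\quad N=|I|+|P|,$$
for all $n>0$ and all finite sets $P,Q$.
\end{lemma}
\begin{proof}
The complex is zero unless $N=|J|+|Q|$. It has a basis of pairs $(\mu,\sigma)$, where
$$\sigma:(I\backslash\mu)\sqcup P\to(J\backslash\mu)\sqcup Q$$
is a bijection, viewed as a set of edges. The differential is a signed sum of contractions. A contraction adds an unmatched pair $(i,j)$ to $\mu$. If $\sigma(i)=j$, it deletes this edge and multiplies by $\delta$. Otherwise it replaces the edges $x\mapsto j$ and $i\mapsto y$ by $x\mapsto y$.

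Choose disjoint subsets $P_{ij}\subset P$ and disjoint subsets $Q_{ij}\subset Q$, for $(i,j)\in I\times J$, all of size
$$\ell=\lfloor\min(|P|,|Q|)/(|I||J|)\rfloor.$$
An edge from $P$ to $Q$ gets weight $1$ if it goes from $P_{ij}$ to $Q_{ij}$ for some $(i,j)$, and weight $0$ otherwise. An edge which meets $I\sqcup J$ gets weight $0$ if it goes from $P_{ij}$ to $j$, or from $i$ to $Q_{ij}$, for some $(i,j)$, and weight $1$ otherwise. The weight of $(\mu,\sigma)$ is the sum of the weights of its edges minus $|\mu|$.

Call an unmatched pair $(i,j)$ \emph{open} if $\sigma^{-1}(j)\in P_{ij}$ and $\sigma(i)\in Q_{ij}$. Contracting an open pair preserves the weight, and every other contraction lowers it. It thus suffices to bound the cohomology of the associated graded complex, in which only open pairs are contracted.

The open pairs of $(\mu,\sigma)$ are disjoint, and contracting them all gives a basis element $(\nu,\rho)$ without open pairs. Conversely, $(\mu,\sigma)$ is recovered from $(\nu,\rho)$ by cutting, for each $(i,j)\in\nu\backslash\mu$, one of the $n_{ij}$ edges of $\rho$ from $P_{ij}$ to $Q_{ij}$. The graded complex is therefore
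$$\bigoplus_{(\nu,\rho)}\;\bigotimes_{(i,j)\in\nu}\big(\mk^{n_{ij}}\to\mk\big),$$
where each factor is the summation map, placed in degrees $0$ and $1$.

A summand has cohomology in positive degree only if some $n_{ij}$ is zero. In that case none of its basis elements has an edge from $P_{ij}$ to $Q_{ij}$. For given $\mu$ and $(i,j)$, the proportion of such bijections $\sigma$ is at most $(1-\ell/N)^\ell$. This decays exponentially, since $\ell$ grows linearly with $N$.
\end{proof}

\begin{lemma}\label{LemHomotopy}
For some $m$ there are a non-zero $x:\unit\to\Omega_m:=(v^\ast)^{\otimes m}\otimes v^{\otimes m}$ and morphisms $h_n:K_n\to K_{n+1}\otimes\Omega_m$ such that
$$dh_n+h_{n-1}d=\id_{K_n}\otimes x\qquad\text{for all }n>0.$$
\end{lemma}
\begin{proof}
We use descending induction, starting from $m=0$, $x=\id$ and $h=0$ in the top degree. Suppose that $n>0$ and that $h_n,h_{n+1},\ldots$ satisfy the equations in degrees above $n$. Then $z=\id\otimes x-dh_n$ satisfies $zd=0$. For each $m'$ we get a linear map
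$$\mk\SG_{m'}=\Hom(\unit,\Omega_{m'})\;\to\; H^n\Hom(K,K_n\otimes\Omega_m\otimes\Omega_{m'}),\qquad x'\mapsto[z\otimes x'].$$
By duality and Lemma~\ref{LemCount}, the target has dimension at most $C'(m'+c)!\,\theta^{m'}$, with $C'$ and $c$ independent of $m'$. For large $m'$ this is less than $m'!$. Hence $z\otimes x'=h_{n-1}d$ for some $x'\ne0$ and some $h_{n-1}$. We replace $x$ by $x\otimes x'\neq 0$, and $h_{n'}$ by $h_{n'}\otimes x'$ for $n'\ge n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmKoszul}]
Since $T$ is faithful, the image $x(T)$ of $x$ is non-zero, and hence a monomorphism. The chain map $\id\otimes x(T)$ thus induces a monomorphism on $H_n(K(T))$. For $n>0$ this monomorphism is zero by Lemma~\ref{LemHomotopy}.
\end{proof}

\begin{rem}
For given $I,J,\delta$, the proof only needs $\mk\SG_m$ to act faithfully for one value of $m$. It therefore applies to super vector spaces of large dimension. If also $|I|,|J|<p$, the dual statement is the injectivity of mixed tensor space over the cap diagrams, from which Ringel duality is derived in \cite[\S 5]{Co1}. The bounds on the dimension in \cite{Co1} are much better than ours.
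\end{rem}

\subsection{Species}

\subsubsection{}
Set $S=I\sqcup J$. A \emph{species} is a family of ind-objects $G[S']$ indexed by the subsets $S'\subset S$. The tensor product of species is
$$(G\otimes G')[S']=\bigoplus_{S'=S_1\sqcup S_2}G[S_1]\otimes G'[S_2].$$
We allow the objects to be graded, with the usual sign rule. For an augmented algebra $R$ and a module $B$, in species or elsewhere, $\Tor^R_\bullet(B,\unit)$ is the homology of the bar complex $B\otimes R_+^{\otimes\bullet}$.

Suppose given disjoint subsets $I_\alpha\subset I$, disjoint subsets $J_\alpha\subset J$, and faithful objects $T_\alpha$ with dimension in $\mk$. Let $B$ be the free commutative algebra in species on objects $B_s$ placed at $\{s\}$, for $s\in S$. Assume that $B_i$ contains $T_\alpha^\ast$ for $i\in I_\alpha$, and that $B_j$ contains $T_\alpha$ for $j\in J_\alpha$, both in degree zero. Let $R^0$ be the free commutative algebra on copies of $\unit$ placed at $\{i,j\}$, for $(i,j)\in\bigcup_\alpha I_\alpha\times J_\alpha$. Coevaluation defines a morphism $R^0\to B$.

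\begin{cor}\label{CorSpecies}
We have $\Tor_n^{R^0}(B,\unit)=0$ for $n>0$.
\end{cor}
\begin{proof}
The Koszul complex of $R^0$ resolves $\unit$, since its component at a non-empty $S'$ is a sum of augmented chain complexes of simplices, one for each admissible perfect matching of $S'$. Hence the $S'$-component of $\Tor$ is the homology of $\bigoplus_\mu\bigotimes_{s\in S'\backslash\mu}B_s$, with $\mu$ ranging over the matchings in $\bigcup_\alpha I_\alpha\times J_\alpha$ supported on $S'$. Filter this complex using the given subobjects of the $B_s$. The associated graded complex is a direct sum of complexes $c\otimes\bigotimes_\alpha K(I'_\alpha,J'_\alpha)(T_\alpha)$, for ind-objects $c$ and subsets $I'_\alpha\subset I_\alpha$ and $J'_\alpha\subset J_\alpha$. Now apply Theorem~\ref{ThmKoszul}.
\end{proof}

\section{Local direct summands}\label{SecSummand}

\subsection{The criterion}

\begin{thm}\label{ThmSummand}
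For objects $X,Y$ of a tensor category, the following are equivalent.
\begin{enumerate}[(i)]
\item $X$ is locally a direct summand of $Y$.
\item $\bB_X\subset\bB_Y$.
\item The morphism $\cO(X,X)\to\cO(X,Y)\otimes\cO(Y,X)$ induced by composition is a monomorphism.
\end{enumerate}
\end{thm}

The substance is that (iii) implies (i), for which we must solve $ba=1$ locally. In \ref{SecIdeal} we define an ideal $H$, the analogue of the ideal of compact operators. In \ref{SecCramer} we solve the equation modulo $H$, and in \ref{SecFlat} we prove the flatness which allows us to correct that solution.

\subsection{An idempotent ideal}\label{SecIdeal}

\subsubsection{}\label{DefRB}
An \emph{ideal} is a family of closed subgroup schemes $H(A,A')\subset\sHom(A,A')$, for $A,A'\in\cA$, stable under composition on both sides with arbitrary morphisms. We set
$$R(A,A')=\cO(H(A,A'))\quad\text{and}\quad B(A,A')=R(A,Y)\otimes R(Y,A').$$
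These are graded algebras, and composition gives a morphism $R\to B$. The definition and the next lemma apply in any rigid abelian category.

\begin{lemma}\label{LemDeform}
Assume that $\Tor_1^{R(X,X)}(B(X,X),\unit)=0$. Assume also that there are $a:X_\Lambda\to Y_\Lambda$ and $b:Y_\Lambda\to X_\Lambda$, with $\Lambda\ne0$, such that $1-ba$ lies in $H$. Then $X$ is locally a direct summand of $Y$.
\end{lemma}
\begin{proof}
We abbreviate $R(X,X)$ and $B(X,X)$ to $R$ and $B$. Over $\Lambda$, consider the morphism
$$H(X,Y)\times H(Y,X)\to H(X,X),\qquad(\alpha,\beta)\mapsto(b+\beta)(a+\alpha)-1=\beta\alpha+b\alpha+\beta a-(1-ba).$$
It makes $\Lambda\otimes B$ an $R$-algebra. The coordinate algebra of the fibre over $0$ is $H_0$ of the corresponding bar complex $\Lambda\otimes B\otimes R_+^{\otimes\bullet}$.

Filter this complex by degree, where the generators of $B$ have degree $1$ and those of $R$ have degree $2$. Only the term $\beta\alpha$ survives in the associated graded complex, which thus has $H_1=0$ by assumption. The filtration is exhaustive and its lowest term is $\Lambda$. Hence $\Lambda$ embeds in $H_0$, and the fibre is non-empty.
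\end{proof}

\subsubsection{}\label{DefH}
Call a cuspidal functor $\varphi$ \emph{small} if $\varphi(Y)$ is not faithful. Since cuspidal functors are additive, the equations $\varphi(f)=0$ for all small $\varphi$ define an ideal $H^1$. Let $D_n\subset\Gamma^n(A^\ast\otimes A')$ be dual to the degree $n$ part of its coordinate algebra. This is a two-sided ideal in the enriched category of \ref{Morita}.

Let $H^m$ be the schematic closure of the composites of $m$ morphisms in $H^1$, through arbitrary objects of $\cA$. A sum of two such composites is a composite through direct sums, so $H^m$ is again an ideal. It corresponds to the ideals $D_n^m$. As $\sE_n$ is finite dimensional, these powers stabilise for each $n$ at an idempotent ideal $D_n^\infty$. In the rest of this section we take
$$H=\bigcap_mH^m,$$
so that $R_n$ is dual to $D_n^\infty$. A cuspidal functor is \emph{active} if its matrix coefficients do not all vanish in $R$. For active $\varphi$, the object $\varphi(Y)$ is faithful.

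\begin{lemma}\label{LemSocle}
Let $\varphi,\psi$ be cuspidal. If $\varphi=\psi$ is active, then $\uHom(\varphi\boxtimes\psi^\ast,R)=\unit$, generated by the matrix coefficient morphism. In all other cases it is zero.
\end{lemma}
\begin{proof}
We can assume that both functors have degree $n$. They correspond to simple modules $L,L'$ of $\sE=\sE_n$, and $D_n^\infty$ corresponds to $D=\sE\varepsilon\sE$ for an idempotent $\varepsilon$. By duality we have to compute the bimodule morphisms $D\to\Hom_{\mk}(L,L')$.

Write $\sE=\sE^{ss}\oplus\mathfrak r$, with $\mathfrak r$ the radical and $\sE^{ss}$ a semisimple subalgebra containing $\varepsilon$. Then $D=\sE^{ss}\varepsilon\sE^{ss}\oplus(\mathfrak rD+D\mathfrak r)$. So the top of the bimodule $D$ is the sum of the $\End_{\mk}(L)$ over the simple modules $L$ with $DL\ne0$.
\end{proof}

\subsection{Cramer's rule}\label{SecCramer}
In this subsection we assume condition (iii) of Theorem~\ref{ThmSummand}. Set $\cO=\cO(X,Y)\otimes\cO(Y,X)$, with universal morphisms $a:X_\cO\to Y_\cO$ and $b:Y_\cO\to X_\cO$.

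\begin{lemma}\label{LemCramer}
Let $F$ be a polynomial functor such that $T=F(X)$ is a non-faithful object of $\cC$. Then $F(ba)$ is invertible over some non-zero $\cO$-algebra.
\end{lemma}
\begin{proof}
We can assume $T\ne0$. Let $u$ be the image under $F$ of the universal endomorphism of $X$ over $\cO(X,X)$, and let $\pi$ be the projection onto the cokernel of $u$. Take $m$ minimal such that some non-zero $x\in\mk\SG_m$ kills $T^{\otimes m}$. After multiplying by a permutation, the component $x'$ of $x$ in $\mk\SG_{m-1}$ is non-zero. Since $\pi u=0$, the permutations which move $m$ do not contribute to
$$0=(\id^{\otimes(m-1)}\otimes\pi)\circ x\circ(u^{\otimes(m-1)}\otimes\id)=(x'\circ u^{\otimes(m-1)})\otimes\pi.$$
Hence the cokernel of $u$ is killed by the ideal generated by the matrix coefficients of $x'\circ u^{\otimes(m-1)}$. By minimality of $m$, this ideal does not vanish at the identity of $X$.

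The same argument applies to the transpose of $u$. The product of the two ideals still does not vanish at the identity, so it is not nilpotent. By (iii), it generates a finitely generated ideal $\fa\subset\cO$ which is not nilpotent.

We now restrict to the complement of the zero locus of $\fa$. Let $\cO'\neq 0$ be the quotient of $\cO$ by its $\fa$-power torsion, and set
$$\Lambda=\varinjlim_r\uHom_{\cO'}(\fa^r\cO',\cO'),$$
where $\uHom_{\cO'}$ is the internal homomorphism object of $\cO'$-modules. As for ordinary rings, composition makes $\Lambda$ a commutative algebra containing $\cO'$.

The endomorphism $F(ba)$ of $\cO'\otimes T$ is a monomorphism, because its kernel is dual to the cokernel of its transpose and so is killed by $\fa$. Its image contains $\fa(\cO'\otimes T)$. The functor $\varinjlim\uHom_{\cO'}(\fa^r\cO',-)$ therefore sends it to an isomorphism. As $T$ is dualisable, this isomorphism is $F(ba)$ on $\Lambda\otimes T$.
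\end{proof}

\begin{prop}\label{PropFredholm}
There is a non-zero $\cO$-algebra over which $1-ba$ lies in $H$.
\end{prop}
\begin{proof}
By (iii), a polynomial functor which vanishes on $Y$ vanishes on $X$. Applying this to the images of elements of $\mk\SG_m$ on $\varphi^{\otimes m}$ shows that $\varphi(X)$ is non-faithful for every small $\varphi$.

Let $F(A)\subset\cO(A,X)$ be the subalgebra generated by the matrix coefficients of all small $\varphi$. These are primitive, so $F(A)$ is a graded Hopf subalgebra. It is a polynomial functor of $A$, and each homogeneous part $F_n(X)$ is non-faithful by Lemma~\ref{LemRegev}. By Lemma~\ref{LemCramer}, the universal $\cO$-algebra over which $F_1(ba),\ldots,F_n(ba)$ are invertible is non-zero. Let $\Lambda$ be the colimit of these algebras.

Put $c=ba$. Then $F(c)$ is an algebra automorphism of $\Lambda\otimes F(X)$, given by pulling back functions along $f\mapsto fc$. Let $\epsilon$ be evaluation at the identity of $X$. By Lemma~\ref{LemMM}, after replacing $\Lambda$ by a non-zero $\Lambda$-algebra, the morphism $\epsilon\circ F(c)^{-1}:F(X)\to\Lambda$ extends to $\cO(X,X)$. The extension is an endomorphism $c'$ of $X_\Lambda$ such that evaluation at $c'c$ agrees with $\epsilon$ on $F(X)$. Thus $\varphi(c'c)=1$ for all small $\varphi$, and $e=1-c'ba$ lies in $H^1$.

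Fix $N$. For large $m$, the morphism $e^m$ satisfies all equations of $H$ of degree at most $N$. Moreover,
$$e^m=1-b'a\qquad\text{for}\quad b'=(1+e+\cdots+e^{m-1})c'b.$$
So the quotient of $\cO$ which imposes these equations on $1-ba$ has a $\Lambda$-point, and is non-zero. Now take the colimit over $N$.
\end{proof}

\subsection{Flatness}\label{SecFlat}

\begin{prop}\label{PropFlat}
For the ideal $H$ of \ref{DefH}, the bifunctors $\Tor_n^R(B,\unit)$ vanish for $n>0$.
\end{prop}

\subsubsection{}
Fix cuspidal functors $\varphi_s$ for $s\in S=I\sqcup J$. For $S'\subset S$, let $\Pi_{S'}$ be the product as in Lemma~\ref{LemCusp} of the factors indexed by $S'$. A bifunctor $G$ then defines a graded species
$$G[S']=\uExt^\bullet(\Pi_{S'},G).$$
The next lemma adapts the standard computation with exponential functors in \cite[\S 1]{FFSS}.

\begin{lemma}\label{LemExp}
\begin{enumerate}[(i)]
\item The cup product $G[-]\otimes G'[-]\to(G\otimes G')[-]$ is an isomorphism.
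\item The algebra $R[-]$ is free commutative on the objects $R[\{i,j\}]$ with $(i,j)\in I\times J$. The algebra $B[-]$ is free commutative on the objects $B[\{s\}]$ with $s\in S$.
\end{enumerate}
\end{lemma}
\begin{proof}
By additivity of the $\varphi_s$, evaluating $\Pi_{S'}$ on direct sums gives $\bigoplus_{S'=S_1\sqcup S_2}\Pi_{S_1}\boxtimes\Pi_{S_2}$. Part (i) thus follows from the adjunction and the K\"unneth formula in \ref{Ext}.

For (ii), we use the adjunction to give each factor of $\Pi_{S'}$ its own variable $A_i$ or $A'_j$. Since $H$ is an ideal, multiplication gives isomorphisms
$$R\Big(\bigoplus_iA_i,\bigoplus_jA'_j\Big)\simeq\bigotimes_{i,j}R(A_i,A'_j),\qquad B\Big(\bigoplus_iA_i,\bigoplus_jA'_j\Big)\simeq\bigotimes_iR(A_i,Y)\otimes\bigotimes_jR(Y,A'_j).$$
The claim for $B$ is now the K\"unneth formula.

For $R$, consider a summand $\bigotimes_{i,j}R_{n_{ij}}(A_i,A'_j)$. By the argument for (i), there are no extensions from an additive functor to a tensor product of two functors of positive degree in the same variable. Hence the summand contributes only if every row and every column of $(n_{ij})$ has exactly one non-zero entry. The K\"unneth formula then identifies $R[S']$ with the sum over the perfect matchings $\mu$ of $S'$ of $\bigotimes_{(i,j)\in\mu}R[\{i,j\}]$.
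\end{proof}

\begin{lemma}\label{LemDegree}
The species $\Tor_n^{R[-]}(B[-],\unit)$ is concentrated in $\uExt$-degrees at least $n$.
\end{lemma}
\begin{proof}
By Lemma~\ref{LemExp} we have $R[-]=R^0\otimes R^{>}$, where $R^0$ is free on the generators of $\uExt$-degree zero and $R^>$ is free on the others. By Lemma~\ref{LemSocle}, $R^0$ has one generator $\unit$ for each $(i,j)$ such that $\varphi_i=\varphi_j$ is active.

For active $\varphi$, the matrix coefficient morphism $\varphi\boxtimes\varphi^\ast\to R$ is a monomorphism, since its source is simple. So if $\varphi_i=\varphi_j=\varphi$, then $B[\{i\}]$ contains $\varphi(Y)^\ast$ and $B[\{j\}]$ contains $\varphi(Y)$, in degree zero. The identity $\varphi(\beta\alpha)=\varphi(\beta)\varphi(\alpha)$ shows that the generator at $\{i,j\}$ is sent to the coevaluation of $\varphi(Y)$.

Since $\varphi(Y)$ is faithful, Corollary~\ref{CorSpecies} applies to $R^0\to B[-]$. By change of rings,
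$$\Tor_n^{R[-]}(B[-],\unit)\simeq\Tor_n^{R^>}(B[-]\otimes_{R^0}\unit,\unit).$$
The right-hand side is a subquotient of $(B[-]\otimes_{R^0}\unit)\otimes(R^>_+)^{\otimes n}$, and $R^>_+$ lies in positive degrees.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropFlat}]
Let $M_\bullet$ be the part of the bar complex $B\otimes R_+^{\otimes\bullet}$ of a fixed degree in $A$ and a fixed degree in $A'$. This is a bounded complex. Suppose that it has homology in positive degree, and let $n>0$ be maximal with $H_n(M_\bullet)\ne0$. By Lemma~\ref{LemCusp} we can choose the $\varphi_s$ so that
$$\uExt^{-n}(\Pi_S,M_\bullet)=\uHom(\Pi_S,H_n(M_\bullet))\ne0.$$

On the other hand, there is a spectral sequence converging to $\uExt^\bullet(\Pi_S,M_\bullet)$ in which $\uExt^t(\Pi_S,M_r)$ contributes to degree $t-r$. By Lemma~\ref{LemExp}(i), its first page is the $S$-component of the bar complex of $R[-]$ and $B[-]$. By Lemma~\ref{LemDegree}, its second page vanishes for $t<r$. Hence $\uExt^{-n}(\Pi_S,M_\bullet)=0$, a contradiction.
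\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem~\ref{ThmSummand}]
If (i) holds over $\Lambda$, then $\Lambda\otimes X^{\otimes n}$ is an $\SG_n$-equivariant summand of $\Lambda\otimes Y^{\otimes n}$, so (ii) follows from \eqref{eqTau}. The degree $n$ part of the morphism in (iii) is dual to composition
$$[Y^{\otimes n},X^{\otimes n}]\otimes[X^{\otimes n},Y^{\otimes n}]\to[X^{\otimes n},X^{\otimes n}].$$
Hence (ii) implies (iii) by Lemma~\ref{LemDom}. Finally, if (iii) holds, then Propositions~\ref{PropFredholm} and~\ref{PropFlat} supply the two assumptions of Lemma~\ref{LemDeform}, which gives (i).
\end{proof}

\begin{cor}
A non-faithful object $X$ is locally isomorphic to an object $Y$ if and only if $\bB_X=\bB_Y$.
\end{cor}
\begin{proof}
If $\bB_X=\bB_Y$, then $Y_\Lambda\simeq X_\Lambda\oplus N$ and $X_\Lambda\simeq Y_\Lambda\oplus N'$ for some $\Lambda\ne0$. So $N^{\oplus m}$ is a summand of $X_\Lambda$ for all $m$. Some non-zero element of $\mk\SG_m$ then kills $(N^{\oplus m})^{\otimes m}$, which forces $N^{\otimes m}=0$. As $N$ is dualisable, $N=0$. The converse is contained in the theorem.
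\end{proof}

\begin{rem}
Criteria for splitting off copies of $\unit$ locally were given in \cite[\S 5.1]{Co2}, extending \cite{De1, De2}. In characteristic zero the analogue of Theorem~\ref{ThmSummand} can be read off from \cite{De2, EHS}. There the identity is the only cuspidal functor, so $H$ is either zero or everything. In characteristic $p$, an object can have faithful and non-faithful Frobenius twists at the same time.
\end{rem}

\section{Fibre functors}\label{SecFibre}

\subsection{Descent}

\begin{ddef}
A tensor category $\cC$ \emph{fibres locally} over a rigid abelian category $\cD$ if there is an exact $\mk$-linear symmetric monoidal functor from $\cC$ to the modules over a non-zero algebra in $\Ind\cD$.
\end{ddef}

Such a functor is faithful. For (super) vector spaces this is the notion of a fibre functor over a non-empty affine (super) scheme in \cite{De1, De2}. For $Z=\unit$, the next lemma is the argument used there.

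\begin{lemma}\label{LemDescent}
Let $\cC\to\cE$ and $\iota:\cD\to\cE$ be tensor functors to a rigid abelian category, and let $Z\in\cD$ be non-zero. Assume that the following hold in $\cE$.
\begin{enumerate}[(a)]
\item For every epimorphism $\pi$ in $\cC$, the morphism $\pi\otimes Z$ is locally split.
\item For every $X\in\cC$, the object $X\otimes Z$ is locally a direct summand of an object of $\cD$.
\end{enumerate}
Then $\cC$ fibres locally over $\cD$.
\end{lemma}
\begin{proof}
By \ref{Alg}, all the splittings exist over one non-zero algebra $\Lambda\in\Ind\cE$. Let $\iota_\ast:\Ind\cE\to\Ind\cD$ be right adjoint to $\iota$. It is lax symmetric monoidal and commutes with tensoring by objects of $\cD$. The algebra $\Lambda_0=\iota_\ast\Lambda$ is non-zero, because $\Hom(\unit,\Lambda_0)=\Hom(\unit,\Lambda)$. Set $F(X)=\iota_\ast(X_\Lambda)$.

By (a), the functor $X\mapsto F(X)\otimes Z=\iota_\ast((X\otimes Z)_\Lambda)$ sends short exact sequences to split ones. Hence $F$ is exact.

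For $\Lambda$-modules $M,N$, consider the morphism $\iota_\ast M\otimes_{\Lambda_0}\iota_\ast N\to\iota_\ast(M\otimes_\Lambda N)$. It is invertible for $M=Y_\Lambda$ with $Y\in\cD$. By (b), it is then invertible for $M=(X\otimes Z)_\Lambda$. Since tensoring with $Z$ is exact and faithful, it is invertible for $M=X_\Lambda$. So $F$ is symmetric monoidal.
\end{proof}

\subsection{Frobenius exact categories}
By \cite[Theorem~C and \S 3]{Co2}, the following conditions on a tensor category are equivalent: it is Frobenius exact; every short exact sequence splits locally; for every monomorphism $\unit\to X$, all the induced morphisms $\unit\to\Sym^nX$ are non-zero.

\begin{thm}\label{ThmFE}
Let $\cC$ and $\cD$ be tensor categories, with $\cD$ Frobenius exact. Then $\cC$ fibres locally over $\cD$ if and only if $\cC$ is Frobenius exact and for every $X\in\cC$ there is $Y\in\cD$ with $\bB_X\subset\bB_Y$.
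\end{thm}
\begin{proof}
The conditions are sufficient by Theorem~\ref{ThmSummand} and Lemma~\ref{LemDescent}, for $\cE=\cC\boxtimes\cD$ and $Z=\unit$.

Conversely, let $F$ be a fibre functor over $\Lambda\in\Ind\cD$. After tensoring with another non-zero algebra, we can assume that all epimorphisms of $\cD$ split over $\Lambda$. Given an epimorphism of modules $M\to\Lambda$, there is a morphism $Q\to M$, with $Q\in\cD$, which lies over an epimorphism $Q\to\unit$. So $M\to\Lambda$ splits. It follows that every dualisable module is projective, and hence a summand of some $Y_\Lambda$ with $Y\in\cD$.

Applying this to $F(X)$ gives $\bB_X\subset\bB_Y$, by \eqref{eqTau}. Moreover, $F$ sends every monomorphism $\unit\to X$ to a split one, so $\unit\to\Sym^nX$ is non-zero.
\end{proof}

\begin{cor}
Let $\cD$ be a tensor category with a tensor functor to an ultrapower of the category of finite dimensional vector spaces. Assume that the dimension of some object in the image tends to infinity along the ultrafilter. Then $\cC$ fibres locally over $\cD$ if and only if $\cC$ is Frobenius exact and each $\bB_X$ consists of Young modules.

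For $p>2$, the same holds for super vector spaces and signed Young modules, if the even and the odd dimension both tend to infinity.
\end{cor}
\begin{proof}
Vanishing of $\tau_W$ and of $\unit\to\Sym^nY$ can be tested in the ultrapower. Hence $\cD$ is Frobenius exact, only (signed) Young modules occur in it, and they all occur for the given object.
\end{proof}

\begin{rem}
The corollary applies to Deligne's interpolation categories in characteristic $p$, see \cite{EHO}. It is the counterpart, without growth condition, of the characterisation of tannakian and super tannakian categories in \cite{Co2}.
\end{rem}

\subsection{Objects with projective tensor powers}

\subsubsection{}\label{RelProj}
Let $G$ be a finite group and $\cF$ a set of subgroups. A $G$-object $M$ in a rigid abelian category is \emph{$\cF$-projective} if the transfers $(M^\ast\otimes M)^{G'}\to(M^\ast\otimes M)^G$, for $G'\in\cF$, are jointly epimorphic. In a tensor category this holds as soon as $\omega(M)$ is projective relative to $\cF$. Indeed, Higman's criterion gives the corresponding statement for $M^\ast\boxtimes M$, as in the proof of Lemma~\ref{LemDom}.

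Let $M$ be $\cF$-projective and $N$ any $G$-object. The unital algebra $(M^\ast\otimes M)^G$ acts on $(M\otimes N)^G$. By the projection formula, the transfers onto $(M\otimes N)^G$ are therefore jointly epimorphic. It follows that $M\otimes N$ is $\cF$-projective.

If $\cF$ contains only the trivial group, we say that $M$ is \emph{$G$-projective}. In that case $N\mapsto(M\otimes N)^G$ is exact. Dually, $N\mapsto(M\otimes N)_G$ is exact and the norm $(M\otimes N)_G\to M\otimes N$ is a monomorphism.

\subsubsection{}\label{Ver}
The tensor categories $\Ver_p\subset\Ver_{p^2}\subset\cdots$ were constructed in \cite{BEO, Co3}. They come with symmetric monoidal functors $\Sigma_n$ from tilting modules of $\SL_2$ to $\Ver_{p^n}$, and $\Sigma_n$ kills the indecomposable tilting module $T(i)$ precisely when $i\ge p^n-1$.

We use one further fact, see \cite{BEO} and \cite[Theorem~2]{Ne}. On tilting modules with weights below $p^n-1$, the functor $\Sigma_n$ is the restriction of an exact functor defined on all $\SL_2$-modules with weights below $p^n-1$. This functor is $\bigoplus_i\Hom(T(i),-)$, with $p^{n-1}-1\le i<p^n-1$, and it kills the simple modules $L(i)$ with $(p-1)p^{n-1}\le i<p^n-1$.

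Let $\St=T(p-1)=L(p-1)$. For $n\ge2$ we define the non-zero object
$$Z_n=\Sigma_2(\St)\otimes\Sigma_3(\St)\otimes\cdots\otimes\Sigma_n(\St)\;\in\;\Ver_{p^n}.$$

\begin{prop}\label{PropFree}
For $m<p^n$, the object $Z_n^{\otimes m}$ is $\SG_m$-projective.
\end{prop}
\begin{proof}
Take $1\le j<n$ and $q=p^j$. The weights of $\St^{\otimes q}$ are at most $(p-1)q<p^{j+1}-1$. We can therefore compute $\tau_W$ on $\Sigma_{j+1}(\St)^{\otimes q}$ by applying the exact functor in \ref{Ver} to $\tau_W(\St^{\otimes q})$. So only Young modules $W$ can occur.

For the trivial module $W$, the image of $\tau_W:\Gamma^q\St\to\Sym^q\St$ is the $j$-th Frobenius twist $L((p-1)q)$ of $\St$, which is killed. Every other Young module is a summand of a module induced from a proper Young subgroup. Hence $\Sigma_{j+1}(\St)^{\otimes q}$ is projective relative to the subgroups $\SG_a\times\SG_{q-a}$ with $0<a<q$.

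Set $E=Z_n^\ast\otimes Z_n$. For $1<m<p^n$, the transfers $\Gamma^aE\otimes\Gamma^{m-a}E\to\Gamma^mE$ with $0<a<m$ are jointly epimorphic. If $m$ is a power of $p$, this follows from the above and \ref{RelProj}. Otherwise it holds because some $\binom{m}{a}$ is prime to $p$. By induction, the transfer $E^{\otimes m}\to\Gamma^mE$ is an epimorphism.
\end{proof}

\begin{rem}
For $m=p$, the proposition reflects the vanishing of the Frobenius functor on projective objects of $\Ver_{p^n}$, see \cite{BEO, EO}. The representations of symmetric groups which arise from projective objects are also discussed in \cite{Co4}.
\end{rem}

\subsection{The universal case}
Fix a non-principal ultrafilter on the integers $n\ge2$ and let $\cV$ be the ultraproduct of the categories $\Ver_{p^n}$. This is a rigid abelian category. Let $Z\in\cV$ be the object $(Z_n^{\oplus n})_n$.

\begin{thm}\label{ThmUniversal}
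Every tensor category over $\mk$ fibres locally over $\cV$. More precisely, it fibres locally over every rigid abelian category $\cD$ with a tensor functor to $\cV$ whose image contains $Z$.
\end{thm}
\begin{proof}
Let $\cC$ be a tensor category and let $\cE$ be the ultraproduct of the categories $\cC\boxtimes\Ver_{p^n}$. It receives tensor functors from $\cC$ and from $\cV$. In $\cE$, the object $Z$ has dimension zero. It is faithful, because $\mk\SG_m$ acts faithfully on $(Z_n^{\oplus n})^{\otimes m}$ for $n\ge m$. By Proposition~\ref{PropFree}, $Z^{\otimes m}$ is $\SG_m$-projective for every $m$. We verify the assumptions of Lemma~\ref{LemDescent}. Take $X\in\cC$ and set $E=X\otimes Z$.

For (a), let $\pi:M\to E$ be an epimorphism. Composition with $\pi$ gives a morphism of graded Hopf algebras
$$\cO(E,E)=\Sym(E\otimes E^\ast)\;\to\;\Sym(E\otimes M^\ast)=\cO(E,M).$$
By \ref{RelProj}, the norm embeds $\Sym^m(E\otimes E^\ast)$ in $(E\otimes E^\ast)^{\otimes m}\subset(E\otimes M^\ast)^{\otimes m}$. This embedding factors through $\Sym^m(E\otimes M^\ast)$, so the displayed morphism is a monomorphism. Lemma~\ref{LemMM}, applied to evaluation at $\id_E$, shows that $\pi$ has a section locally.

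For (b), we apply Lemma~\ref{LemDeform} to the objects $E$ and $Z$, with $H=\sHom$ and $a=b=0$. Here
$$R=\Sym(E\otimes E^\ast)\quad\text{and}\quad B=\Sym(E\otimes Z^\ast)\otimes\Sym(Z\otimes E^\ast).$$
Take sets $I,J$ of sizes $r,s$. Let $N_\bullet$ be the $(I\sqcup J)$-component of the bar complex in Corollary~\ref{CorSpecies}, for the single faithful object $Z$, with $B_i=Z^\ast$ for all $i\in I$ and $B_j=Z$ for all $j\in J$. It is exact in positive degrees and carries an action of $\SG_r\times\SG_s$. The part of $B\otimes R_+^{\otimes\bullet}$ of degree $r$ in $E$ and $s$ in $E^\ast$ is
$$\big(N_\bullet\otimes E^{\otimes r}\otimes(E^\ast)^{\otimes s}\big)_{\SG_r\times\SG_s}.$$
Since $E^{\otimes r}\otimes(E^\ast)^{\otimes s}$ is $(\SG_r\times\SG_s)$-projective, this complex is exact in positive degrees by \ref{RelProj}. Hence $\Tor_1^R(B,\unit)=0$, and $E$ is locally a direct summand of $Z$.
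\end{proof}

\begin{prop}
For every $N$ there is an $n$ such that $\Ver_{p^n}$ does not fibre locally over any ultrapower of $\Ver_{p^N}$.
\end{prop}
\begin{proof}
Let $P\to\unit$ be the projective cover in $\Ver_{p^N}$. By geometric reductivity, see \cite{Co5}, $\Sym^qP\to\unit$ has a section $s$ for some $q>0$. Put $m=pq$. The morphism $s^p:\unit\to\Sym^mP$ is killed by the norm, because the $p$ cyclic permutations of its factors contribute equally.

As $P\to\unit$ factors through every epimorphism onto $\unit$, the category $\Ver_{p^N}$ has the following property: for every epimorphism $Q\to\unit$, the kernel of the norm $\Sym^mQ\to Q^{\otimes m}$ maps onto $\unit$. The property passes to any ultrapower $\cD$.

It also passes to any $\cC$ with a fibre functor $F$ over an algebra in $\Ind\cD$. Indeed, for an epimorphism $X\to\unit$ in $\cC$, there is a morphism $Q\to F(X)$ lying over an epimorphism $Q\to\unit$ in $\cD$. For $p^n>m$, however, the property fails for the evaluation $Z_n^\ast\otimes Z_n\to\unit$, by Proposition~\ref{PropFree}.
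\end{proof}

\end{document}
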